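\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sI}{{\mathsf I}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bxi}{\bar\xi}
\newcommand{\ls}{\lesssim}

\title{Larkin's law for the random field XY model in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest neighbor XY model in a weak isotropic Gaussian random
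field, at low temperature and in sufficiently high dimension. We prove that,
along a sequence of tori, the fluctuations of the spins around the direction of
the magnetization converge to the Gaussian field with spectral density
$|\bk|^{-4}$. In these dimensions this confirms a prediction of Larkin and of
Imry and Ma.
\end{abstract}

\section{Introduction}

In 1970 Larkin \cite{La} argued that an elastic medium, pulled at every point by
independent random forces, is displaced by a field whose spectral density is of
order $|\bk|^{-4}$. Five years later Imry and Ma \cite{IM} reached the same
conclusion for ferromagnets with a continuous symmetry in a random field. The
basic example is the {\it random field XY model}. Its spins $\sigma_x$,
$x\in(\Z/n\Z)^d$, are unit vectors in $\R^2=\mathbb C$, and their law $\mu$ has
density proportional to
\begin{equation}\label{eq:model}
\exp\Big(\beta\sum_{x\sim y}\sigma_x\cdot\sigma_y+\beta\ep\sum_x h_x\cdot\sigma_x\Big),
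\end{equation}
where the {\it disorder} $(h_x)$ consists of independent standard Gaussian vectors.

For $\ep=0$ the model orders at low temperature when $d\ge3$ \cite{FSS}. For
$\ep>0$ the prediction has two halves. If $d\le4$ there is no order. If $d\ge5$,
the ordered phase survives a weak field, and its transverse fluctuations obey
Larkin's law. Their correlations then decay like $|x|^{4-d}$, as those of the pure
model do in dimension $d-2$ (see \cite{AIM,Yo}).

Aizenman and Wehr \cite{AW} proved the first half, and Dario, Harel and Peled
\cite{DHP} made it quantitative. For Ising spins, order in $d\ge3$ was proved by
Imbrie \cite{Im} and by Bricmont and Kupiainen \cite{BK}, and a short proof was
found by Ding and Zhuang \cite{DZ}. These proofs rely on Peierls contours. The
closest work we know on the second half concerns real valued surfaces
\cite{DHP2,DEHP}. In particular Dembin, Elboim, Hadas and Peled \cite{DEHP} show
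that minimizers of a quadratic energy in a periodic random potential are localized
for $d\ge5$. This corresponds to dropping the vortices and the anharmonic terms from
(\ref{eq:model}). Order of continuous spins is also known for other kinds of
disorder, namely uniaxial fields \cite{Cr} and Nishimori disorder \cite{GS}.

We establish Larkin's law for the model (\ref{eq:model}) itself when $d$ is large.
For a function $f$ on $(\R/\Z)^d$ let
\[
\sigma_n(f)=n^{-d/2-2}\sum_x f(x/n)\,\sigma_x .
\]

\begin{thm}\label{thm:main}
There is $d_0$ such that the following holds for $d\ge d_0$, $\beta\ge\beta_0(d)$
and $0<\ep\le\beta^{-1/2}$. There are constants $m,c>0$ such that, as $n\to\infty$
along the sequence $(\ell_k)$ defined in (\ref{eq:scales}), under the joint law of
$(h,\sigma)$,
\[
\Big(n^{-d}\sum_x\sigma_x\,,\ \sigma_n(f)\Big)\ \longrightarrow\
\Big(m\,e^{i\Theta},\ c\,ie^{i\Theta}\,\mathcal W\big((-\Delta)^{-1}f\big)\Big)
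\]
in distribution, jointly for any finite set of real trigonometric polynomials $f$
of mean zero. Here $\Theta$ is a uniform angle and $\mathcal W$ is an independent
white noise.
\end{thm}

The statement presupposes long range order. We know of no published proof of it for
this model, so it is derived on the way. Our $d_0$ is very large, and we prove
nothing for $5\le d<d_0$ or at zero temperature.

The main tool is a sequence of block spins. Put
\begin{equation}\label{eq:scales}
L_0=\lfloor\beta^{1/(200d)}\rfloor,\quad L_{k+1}=\lceil L_k^{1.01}\rceil,\quad
\ell_k=L_0\cdots L_{k-1},\quad P_k=2\pi\sqrt\beta\,\ell_k^{d/2-1}.
\end{equation}
The field $\theta^k$ lives on the torus of side $n/\ell_k$ and takes values in
$\R/P_k\Z$, on which $|\cdot|$ denotes distance to $0$. Each of its sites stands for a
{\it cell} of $\ell_k^d$ original sites. We start from
$\sigma_x=\exp(2\pi i\theta^0_x/P_0)$. Given $\theta^k$, divide its torus into blocks
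$B$ of side $L_k$, and let $\bar\theta_B$ minimize
$\alpha\mapsto\sum_{x\in B}|\theta_x^k-\alpha|^2$. (The minimizer is a.e.\ unique,
since the minimum is Lipschitz in $\theta^k$ and its gradient determines the
minimizer.) Draw the $\theta^{k+1}_B$ independently, with densities proportional to
\[
\exp\big(-\tfrac12\big|\theta^{k+1}_B-L_k^{d/2-1}\bar\theta_B\big|^2\big).
\]
Let $\rho_k$ be the density of the image of the unnormalized measure
(\ref{eq:model}). Theorem \ref{thm:main} will be deduced from the following description
of $\rho_k$.

\begin{thm}\label{thm:rg}
Under the assumptions of Theorem \ref{thm:main}, every $\rho_k$ is admissible in the
sense of Definition \ref{def:adm}.
\end{thm}

Roughly, this says that $\rho_k$ is the product of a Gaussian factor, a random
potential which is almost affine, and a dilute gas of positive weights.

The method is a renormalization group with small and large fields, as in Gaw\c edzki
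and Kupiainen \cite{GK}, Brydges and Yau \cite{BY} and Ba\l aban \cite{Ba}. From
\cite{BK} we take the idea of carrying the rare regions of bad disorder until they are
small on the current scale. Smoothing a perturbation by one Gaussian integration
appears in \cite{CDM}, and shifting the Gaussian field while using convexity of the free
energy goes back to \cite{SS,AW}.

Theorem \ref{thm:rg} is proved in Section \ref{sec:rg}. In Section \ref{sec:obs} we follow
the random forces and the magnetization through the scales. Section \ref{sec:main}
contains the proof of Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:rg}}\label{sec:rg}

We drop the index $k$, and a prime refers to level $k+1$. Put
\[
M=L^d,\quad \gamma=L^{1-d/2},\quad \Phi=M^{1/1000},\quad T=\Phi^4,\quad \nu=L^{1/200},
\]
and $p=2000d$, $p_1=300p$, $p_2=10^5dp_1$. By induction $M^{40}\le P\le M^{101}$ and
$\ell^d\le M^{100}$. In particular $P^{1/p}\le L^{0.06}$.

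We write $X\ls Y$ if $X\le L^CY$, where $C$ is an {\it absolute} constant and
$\beta\ge\beta_0(d)$. Thus $\ls$ absorbs constants $C_d$ and factors $L^{o(1)}$. We take
$d_0$ so large that the finitely many factors $L^C$ that occur are less than
$\Phi^{1/1000}$.

Lattice distances are in the maximum norm, and $A^{+t}$ is the $t$-neighborhood of $A$. A
set is $R$-connected if it is connected by steps of length at most $R$. For a vector,
$|\cdot|$ is the $\ell^2$ norm and $\|\cdot\|$ is the maximum norm on the relevant cube.
The $L^p$ norm over the disorder is $\|\cdot\|_p$. We write $r(X)=\sum_{x\in X}r_x$, and
likewise for other functions of a site or a block. A number $\alpha$ also denotes the
constant configuration.

Let $\|\nabla\theta\|_x$ be the largest value of $|\theta_y-\theta_{y'}|$ on an edge of
$x^{+R}$. The site $x$ is {\it irregular} if $\|\nabla\theta\|_x>T$, and $\Irr(\theta)$ is
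the set of such sites.

\begin{defn}\label{def:adm}
The density $\rho$ is {\bf admissible} if there are deterministic $R\ge\log L$ and
$\omega,\lambda,1/b\ge1$, all of size $L^{o(1)}$, such that on every torus of side at least
$R^3$, up to a deterministic factor,
\begin{equation}\label{eq:rep}
\rho(\theta)=\exp\Big(\sum_x\big(W_x(\theta)-Q_x(\theta)\big)\Big)
\sum_{X\supseteq\Irr(\theta)}K(X,\theta),
\end{equation}
and the following hold with random variables $r_x\in[0,M^{-3/4}]$ and
$N_x\in\{0\}\cup[1,\infty)$.

\smallskip\noindent
(I) $Q_x$ and $W_x$ depend on $\theta$ in $x^{+R}$. The disorder enters $W_x,r_x,N_x$ only
through $x^{+3R}$, and $W_x$ is integrable. $K(X,\theta)$ depends on $\theta$ and the
disorder in $X^{+3R}$. These local objects do not depend on the torus. They are covariant
under translations, and invariant when $O(2)$ acts on $\theta$ and $h$ together.

\smallskip\noindent
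(II) $Q_x$ is deterministic, and
$\lambda^{-1}|\theta_y-\theta_x|^2\le Q_x\le\lambda\|\nabla\theta\|_x^2$ for $y\sim x$. On
real configurations of oscillation at most $P/8$ it equals a quadratic form $q_x$. If
$\sum_xq_x(\phi)=\frac12\phi\cdot A\phi$, then the symbol of $A$ satisfies
$\omega^{-1}|\bk|^2\le\hat A(\bk)\le\omega|\bk|^2$.

\smallskip\noindent
(III) For all $\alpha$ and $\theta$, $|W_x(\theta)-W_x(\alpha)|\le\Phi(1+\|\theta-\alpha\|)$.
On $\|z\|\le\Phi^5$, the function $z\mapsto W_x(\alpha+z)$ is within $r_x$ of an affine
function.

\smallskip\noindent
(IV) $K\ge0$, and $K(X,\theta)$ is the product of its values on the $R$-connected components
of $X$, called {\bf polymers}. For a polymer $X$,
\[
K(X,\theta)\le r(X)L^{-|X|}\exp\big(N(X)+(1-b)\,Q(X\cap\Irr(\theta))\big).
\]

\noindent
(V) $\|r_x\|_p\le M^{-4}$, $\ \P(N_x>0)\le M^{-p_1}$ and $\ \E(N_x/\nu)^{p_2}\le M^{-p_1}$.
\end{defn}

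All the sites whose cube contains a given edge of gradient more than $T$ are irregular. So by
(II), if $I$ is a union of connected components of $\Irr(\theta)$, then
\begin{equation}\label{eq:coer}
T^2|I|\le\sum_{x\in I}\|\nabla\theta\|_x^2\ls Q(I).
\end{equation}

We use the inequalities of Hoeffding, Rosenthal and Burkholder. To apply them to sums of
variables with dependence range $L^{o(1)}$, we split the sum into $L^{o(1)}$ independent
families. We also use the following case of the theorem of Koteck\'y and Preiss \cite{KP}.

\smallskip\noindent
{\bf (KP)} {\it Let $R=L^{o(1)}$. Consider a gas of $R$-connected sets $X$ at mutual distances
more than $R$, with complex weights of modulus at most $L^{-|X|/2}$. Its partition function is
not zero, and the logarithm is the sum of the cluster expansion. The absolute values of the
clusters containing a given site, multiplied by $L^{{\rm size}/4}$, sum to at most $1$.}

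\begin{proof}[Proof of Theorem \ref{thm:rg}]
At level $0$ take $R=\lceil\log L\rceil$, $b=1/4$, $r_x=M^{-10}$ and
$Q_x=\frac14\sum_{y\sim x}|\theta_y-\theta_x|^2$. The difference
$v_x=Q_x-\frac\beta2\sum_{y\sim x}(1-\sigma_x\cdot\sigma_y)$ lies in $[0,0.6\,Q_x]$, and is at
most $M^{-100}$ if $x$ is regular. If $|h_x|\le\Phi$, let $W_x=\beta\ep h_x\cdot\sigma_x$ and
$N_x=0$. Otherwise let $W_x=-\beta\ep|h_x|$ and $N_x=3\sqrt\beta|h_x|$, and add
$\beta\ep(|h_x|+h_x\cdot\sigma_x)$ to $v_x$. Put
\[
K(X,\theta)=\prod_{x\in X\cap\Irr}e^{v_x}\prod_{x\in X\setminus\Irr}(e^{v_x}-1).
\]
Here, and at all later levels, we replace $K(X,\theta)$ by $0$ if $X^{+R}\setminus X$ contains
an irregular site. This does not affect (\ref{eq:rep}). Then (IV) follows from
(\ref{eq:coer}), (III) follows from $\ep\le\beta^{-1/2}$, and the rest is clear.

Now let $\rho$ be admissible. We write $\theta=\theta^k$ and $\psi=\theta^{k+1}$. Distances
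between blocks are measured on the new torus.

\medskip\noindent{\bf Change of variables.}
Let $(\Omega\phi)_B=\gamma^{-1}M^{-1}\sum_{x\in B}\phi_x$. Then $\Omega^*\Omega=L^{-2}\Pi$, where
$\Pi$ averages over blocks. Let $\Gamma=(A+\Omega^*\Omega)^{-1}$.

\begin{lemma}\label{lem:op}
Let $R_1=\lceil C_d\,\omega\log L\rceil$ with $C_d$ large. There are operators $S$ and $H$,
commuting with block translations and of range at most $R_1/10$ blocks, such that
$S-\Gamma^{1/2}$ and $H-\Gamma\Omega^*$ have absolute row and column sums at most $M^{-30}$, and
\[
H1=\gamma1,\qquad |H(x,B)|\ls\gamma,\qquad \sum_y\big(|S(x,y)|+|S(y,x)|\big)\ls1 .
\]
Moreover $(C_d\omega)^{-1}\le\Gamma\le C_d\omega L^2$, and, viewing $\psi$ as constant on blocks,
\begin{equation}\label{eq:Hen}
|\nabla H\psi|+L^{-1}|H\psi-\gamma\psi|\le C_d\,\omega\,|\nabla\psi| .
\end{equation}
\end{lemma}

This lemma and the next three are proved at the end of the section. Put $R_2=100R_1$ and
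$R'=2R_2$.

Define the vector $w_x(\alpha)$, supported on $x^{+R}$, by averaging over $\alpha$, with a
standard Gaussian kernel, the difference quotients
\[
\Phi^{-5}\big[W_x(\alpha+\tfrac12\Phi^5\delta_y)-W_x(\alpha-\tfrac12\Phi^5\delta_y)\big].
\]
By (III), $w_x$ is entire and $|w_x(\alpha)|\ls\Phi$ for real $\alpha$. Also, for
$\|z\|\le\Phi^5$ and complex $|s|\le1$,
\begin{equation}\label{eq:w}
|W_x(\alpha+z)-W_x(\alpha)-w_x(\alpha)\cdot z|\ls r_x,\qquad
|w_x(\alpha+s)-w_x(\alpha)|\ls r_x|s| .
\end{equation}
Reflection about $\alpha$ shows that $\E w_x(\alpha)=0$. Let $w_B=\sum_{x\in B}w_x$.

Let $\psi^B_{B'}$ be the representative of $\psi_{B'}-\psi_B$ in $(-P'/2,P'/2)$, or $0$ if there
is none. For fixed $\psi$ we replace $\theta$ by a real variable $\xi$:
\begin{gather*}
u_x=\gamma\psi_B+(H\psi^B)_x\quad(x\in B),\qquad g=S^*\sum_xw_x(u_x),\\
\bxi=\xi+g,\qquad \zeta=S\bxi,\qquad \theta=u+\zeta,\qquad \|\zeta\|\le P/2 .
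\end{gather*}
The Jacobian is constant, and $\|g\|\ls\Phi$. The energy of a block is
\[
\cE_B=\sum_{x\in B}Q_x(\theta)+\tfrac12|\psi_B-\bar\theta_B/\gamma|^2 .
\]
Choose linear maps $e_B$ of real fields with
$|e_B(\phi,\psi)|^2=\sum_{x\in B}q_x(\phi)+\frac12((\Omega\phi)_B-\psi_B)^2$. Put
$y_B=e_B(H\psi^B,\psi^B)$ and $(\sI\xi)_B=e_B(S\xi,0)$. With $\|\psi^B\|$ taken over $B^{+R_1}$,
define
\begin{align*}
Q^0_B&=|y_B|^2+\|\psi^B\|^2\,1\{\|\psi^B\|>P'/8\},\\
\Delta_B&=Q^0_B-|y_B|^2+|(y+\sI\bxi)_B|^2-\cE_B
-\bxi_B\cdot\big(2\sI^*y+\sI^*\sI\bxi-\tfrac12\bxi\big)_B .
\end{align*}
Expanding the square gives, for every set $U$ of blocks,
\begin{equation}\label{eq:id}
\Delta(U)+\cE(U)=Q^0(U)+\tfrac12|\bxi_U|^2+(2y+\sI\bxi)\cdot(1_U\sI-\sI1_U)\bxi .
\end{equation}

Call $B$ {\it heavy} if $|\xi_B|^2>M\Phi^6$, or if $|\psi_B-\psi_{B'}|^2>M\Phi^6$ for a neighbor
$B'$. Call $B$ {\it tame} if no block of $B^{+2R_1}$ is heavy. Near a tame block all the fields
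oscillate much less than their periods. There $\cE_B=|(y+\sI\bxi)_B|^2$ and
$2\sI^*y=S^*(\Gamma^{-1}H-\Omega^*)\psi^B$. Since $2\sI^*\sI=S^*\Gamma^{-1}S$, Lemma
\ref{lem:op} gives, for tame $B$,
\begin{equation}\label{eq:tame}
|\Delta_B|\le M^{-10},\qquad \cE_B\ls M\Phi^6,\qquad \|u-\gamma\psi_B\|\ls\Phi^3\ \text{ near }B.
\end{equation}

Apply (\ref{eq:id}) to the whole torus, where its last term vanishes, and use
$-\frac12|\bxi|^2=-\frac12|\xi|^2-\sum_xw_x(u_x)\cdot\zeta+\frac12|g|^2$. Up to a constant,
\begin{equation}\label{eq:int}
\rho'(\psi)=e^{-\sum_BQ^0_B}\int1\{\|\zeta\|\le P/2\}\prod_Be^{a_B}
\sum_{X\supseteq\Irr(\theta)}K(X,\theta)\;e^{-|\xi|^2/2}\,d\xi,
\end{equation}
where
\[
a_B=\Delta_B+\sum_{x\in B}\big(W_x(\theta)-w_x(u_x)\cdot\zeta+\tfrac12g_x^2\big).
\]
Let $a^0_B(\psi)=\sum_{x\in B}(W_x(u)+\frac12g_x^2)$. A coordinate $\xi_x$ is {\it large} if
$|\xi_x|>\Phi^2$, and $\cL$ is the set of blocks containing one. Let
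$V=(\cL\cup\Irr(\psi))^{+10R_1}$. Let $\bar r_B$ be the sum of $r_x$ over the blocks of
$B^{+10R_1}$, and put
\[
s_B=L^{C_0}(\bar r_B+M^{-10}),\qquad j_B=\min(Ls_B,M^{-0.49}),
\]
with $C_0$ a large absolute constant. If $B\notin V$, then $\|\theta-\gamma\psi_B\|\ls\Phi^2$
near $B$. So the sites of $B$ are regular, the indicator imposes nothing on $B$, and
$|a_B-a^0_B|\le s_B$ by (\ref{eq:w}).

\medskip\noindent{\bf Defects.}
A {\it defect} is a site with $N_x>0$. Split the defects into $10R_1L$-connected groups. A group,
and each of its sites, is {\it mild} if its diameter is at most $\sqrt L$ and the sum of its
$N_x$ is at most $\nu^2$. This is decided within $12R_1$ blocks. For a mild group let $D$ be its
$\nu^4$-neighborhood, so that $|D^{+3R}|\ls M^{1/50}$. Put
\[
t_D(\theta)=\sum_{X\subseteq D}K(X,\theta)\quad\text{if }D\cap\Irr(\theta)=\emptyset,
\qquad t_D(\theta)=1\quad\text{otherwise.}
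\]
By (IV), $1\le t_D\le e^{\nu^2+1}$.

In the first case we sum in (\ref{eq:int}) over the polymers contained in $D$, keeping the other
polymers fixed. The result is $t_D$ times a ratio, which equals $1$ if no other polymer comes
within $R$ of $D$. Since $K\ge0$, the ratio always lies in $[0,1]$. The polymers which are not
summed in this way are called {\it explicit}. Let $\tilde K(X,\theta)$ be the weight of an explicit
polymer $X$, times the ratio that it produces when it is alone. A polymer that contains a mild
defect and leaves $D$ has at least $\nu^4/R-1$ sites in $D$. So for polymers not contained in any
$D$, the bound (IV) holds with $L^{-|X|/2}$ in place of $L^{-|X|}$ and with only the non-mild
defects counted in $N(X)$.

Let $E_0$ be the expectation over independent standard Gaussians $\xi_x$ conditioned not to be
large. Let $Z_D(\psi)=E_0t_D$, and let $E_*$ be $E_0$ tilted by $\prod_Dt_D/Z_D$. Different $t_D$
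depend on disjoint sets of coordinates, so this is a probability measure. Put $Z_B=Z_D$ if the
lexicographically first site of $D$ lies in $B$, and $Z_B=1$ if there is no such $D$.

\medskip\noindent{\bf Expansion.}
For $B\notin V$ write $e^{a_B-a_B^0+s_B}=1+(e^{a_B-a_B^0+s_B}-1)$, and expand the product in
(\ref{eq:int}). All terms are nonnegative. A polymer is {\it short} if $|X|\le\sqrt L$. The
{\it centers} of a term are the following blocks:
\begin{itemize}
\item the blocks of $\cL\cup\Irr(\psi)$;
\item the blocks at which the second summand was chosen;
\item the block containing the first site of each short explicit polymer;
\item all blocks that meet a long explicit polymer.
\end{itemize}
We obtain, up to a constant,
\begin{equation}\label{eq:J}
\rho'(\psi)=\exp\Big(\sum_B\big(a^0_B-s_B+\log Z_B-Q^0_B\big)\Big)
\sum_{Y\supseteq\Irr(\psi)}J(Y,\psi).
\end{equation}
Here $J(Y)\ge0$ collects the terms whose set of centers is $Y$, and $J(\emptyset)=1$. A center
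involves only data within $15R_1$ blocks of it, including the tilt. Hence $J$ is multiplicative
over $R_2$-connected components.

\medskip\noindent{\bf The new potential.}
The terms of first order are
\[
F_B(\psi)=\log Z_B+E_*\Big[a_B-\Delta_B+
\sum_{X\text{ short, with center }B}\tilde K(X,\theta)\Big].
\]
Call $B$ {\it spoiled} if $\bar r_B>M^{-1/2}$ or
$\sup_\alpha\|H^*w_B(\alpha)\|>\Phi^{1.005}$.

\begin{lemma}\label{lem:small}
There is a deterministic quadratic form $\tilde q$ in the variables of $B^{+R_1}$, with
$|\tilde q(z)|\le M^{-2}\|z\|^2$, for which the following holds. If $B$ is not spoiled and
$\|z\|\le2\Phi'^5$, then
\begin{equation}\label{eq:F}
F_B(\alpha/\gamma+z)=F_B(\alpha/\gamma)+H^*w_B(\alpha)\cdot z+O(M^{-0.4}).
\end{equation}
Let $\mathrm{aff}_B$ be the supremum over $\alpha$ of the distance of
$F_B(\alpha/\gamma+z)-\tilde q(z-z_B)$ from the affine functions on $\|z\|\le\Phi'^5$, with
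$\mathrm{aff}_B=0$ for spoiled $B$. Then $\mathrm{aff}_B\le M^{-0.9}$ and
$\|\mathrm{aff}_B\|_p\le M^{-4.3}$.
\end{lemma}

Let $\hat Q_B$ be the average of $Q^0$ over $B^{+2R_1}$, and put
$Q'_B=\hat Q_B-\tilde q(\psi^B)$. For unspoiled $B$ let $\hat W_B(\psi)=F_B(\psi)-\tilde q(\psi^B)$
if $\|\psi-\psi_B\|\le2\Phi'^5$ on $B^{+R'}$. Otherwise let $\hat W_B(\psi)$ be the value of $F_B$ at
the constant $\psi_B$. For spoiled $B$ let $\hat W_B$ be the average of $a_B^0$ over constant
configurations. The potential $W'_B$ will differ from $\hat W_B$ by a constant. Put
\begin{align*}
r'_B&=\min\big(M'^{-3/4},\ \mathrm{aff}_B+L^{C_0}(j_B^2+M^{-10})\big),\\
N'_B&=(\log L)^2\sum_{x\text{ non-mild, in }B^{+1}}N_x
\;+\;M^{400}\,1\{B^{+R'}\text{ contains a spoiled block}\}.
\end{align*}
Property (III) follows from Lemma \ref{lem:small}, applying (\ref{eq:F}) in unit steps to compare
distant constants.

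We check (II). Averaging the triangle inequality over paths gives the Poincar\'e inequalities
\begin{equation}\label{eq:poin}
\sum_{x\in B}|\theta_x-\bar\theta_B|^2\le C_d\lambda L^2\cE_B,\qquad
|\psi_B-\psi_{B'}|^2\le C_d\lambda(\cE_B+\cE_{B'})\quad(B\sim B').
\end{equation}
They hold for circle valued and for real fields. If $\|\psi^B\|\le P'/8$, the second one applied to
$(H\psi^B,\psi^B)$ gives $|\psi_B-\psi_{B'}|^2\le C_d\lambda(Q_B^0+Q^0_{B'})$. Otherwise this bound
follows from the second term of $Q^0_B$. (In that term we read $\|\psi^B\|$ as a distance on the
circle.) Thus $\hat Q_B$ controls every edge of $B^{+R_1}$, and
$|\tilde q(\psi^B)|\le\hat Q_B/M$. The upper bound on $Q'_B$ follows from (\ref{eq:Hen}). Finally, up
to an error $M^{-1}|\nabla\psi|^2$,
\begin{equation}\label{eq:block}
\psi\cdot A'\psi=\min_\phi\big(\phi\cdot A\phi+|\Omega\phi-\psi|^2\big).
\end{equation}
The right side lies between $(C_d\omega)^{-1}|\nabla\psi|^2$ and $C_d\omega|\nabla\psi|^2$, by the
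Poincar\'e inequality and by multilinear interpolation. So (II) holds with $\omega'=C_d\omega$ and
$\lambda'=C_d(\lambda+\omega^3)R'^{2d}$.

The exponent in (\ref{eq:J}) equals $\sum_B(\hat W_B-Q'_B+d_B)$, where
\[
d_B=a_B^0-s_B+\log Z_B-\hat W_B-\tilde q(\psi^B).
\]
Below, $\Upsilon$ stands for a power of $\lambda\omega R'$ with exponent depending only on $d$.

\begin{lemma}\label{lem:large}
There is $b_1=b/\Upsilon$ such that the following holds. Let $Y$ be an $R_2$-component of a set
containing $\Irr(\psi)$, and let $I=Y\cap\Irr(\psi)$. Then
\[
J(Y,\psi)\le\exp\big((1-b_1)\hat Q(I)+\tfrac18N'(Y)+|I|\big)\prod_{B\in Y\setminus I}j_B .
\]
The terms with $\cL\ne\emptyset$ obey this bound with an extra factor $e^{-\Phi}$. Moreover
$|d_B|\le M^{300}$. If $B$ is not spoiled, then $|d_B|\ls j_B$ when $B$ is regular, and
$|d_B|\ls\Phi^{-2}\|\nabla\psi\|_B^2$ when $B$ is irregular.
\end{lemma}

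\begin{lemma}\label{lem:tail}
A block is spoiled with probability at most $e^{-L}$, and $r'_B,N'_B$ satisfy (V).
\end{lemma}

\noindent{\bf The new polymers.}
Call $B$ {\it hot} if $N_B'>0$, in which case $N'_B\ge(\log L)^2$. A component of $Y$ is
{\it special} if it contains a hot or an irregular block. Fix the union $\cS$ of the special
components. The others form a gas outside $\cS^{+R_2}$, with weights $J(Y)\le\prod_{B\in Y}j_B$. Let
$\Xi(Y)$ be the partition function of this gas restricted to $Y$, and
\[
U_Y=\sum_{Y_1\subseteq Y}(-1)^{|Y\setminus Y_1|}\log\Xi(Y_1).
\]
The whole gas contributes $\exp\sum_YU_Y$, the sum being over $R_2$-connected $Y$ outside
$\cS^{+R_2}$. Let $j=\max_{B\in Y}j_B$, and multiply each weight $J(Y_1)$ by $t^{|Y_1|}$. Then $U_Y$
vanishes to order $|Y|$ at $t=0$, and by (KP) it is at most $2^{|Y|}|Y|$ for $|t|\le1/(Lj)$.
Therefore $|U_Y|\le|Y|(2Lj)^{|Y|}$.

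For $B\notin\cS^{+R_2}$ we add $d_B$ to $U_{\{B\}}$. If $B$ is not hot, then
\[
J(\{B\})=E_*\Big[a_B-a_B^0+s_B+\sum_X\tilde K(X,\theta)\Big]+O(j_B^2),
\]
with the same sum as in $F_B$. The first order cancels, and $|U_{\{B\}}|\ls j_B^2+M^{-10}$. If $B$ is
hot, then $U_{\{B\}}=d_B$. So, with $\delta=L'^{-2}$, we have $|U_Y|\le u_Y$, where
\[
u_Y=\begin{cases}N'_B/8&\text{if }Y=\{B\}\text{ and $B$ is hot},\\
M^{-10}\delta^{2|Y|}&\text{if }|Y|>25,\\
r'(Y)\,\delta^{2|Y|}&\text{otherwise.}\end{cases}
\]
The sum $\sum_Yu_Y$ does not depend on $\psi$. Up to a deterministic term it is a sum over $B$ of
functions of $(r'_B,N'_B)$. We subtract these from $\hat W_B$ to get $W'_B$. What remains of
(\ref{eq:J}) is
\[
\sum_{\cS}J(\cS)\,e^{d(\cS^{+R_2})}\prod_Y
\Big(1+\big(e^{u_Y+U_Y1\{Y\cap\cS^{+R_2}=\emptyset\}}-1\big)\Big).
\]
Expand the product. Let $K'(X',\psi)$ be the sum of the terms for which the union of $\cS$ and the
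chosen sets $Y$ is $X'$. Then $K'$ is nonnegative and multiplicative over $R'$-components, and
(\ref{eq:rep}) holds at the new level.

A chosen set $Y$ has weight at most $3r'(Y)\delta^{2|Y|}$, times $e^{N'_B/2}$ if it is a hot
singleton. Let $b'=b_1/4$. By Lemma \ref{lem:large} and (\ref{eq:coer}), a special component $Y$,
together with the factors $e^{|d_B|}$ for $B\in Y^{+R_2}$, has weight at most
\[
r'(Y)\,\delta^{2|Y|}\exp\big((1-b')Q'(I)+\tfrac12N'(Y)\big).
\]
Here a hot or irregular block pays for the prefactor, since $r'_B\ge M^{-10}$. As
$6\sum_{Y\ni B}\delta^{|Y|}\le1$, the sum over the families that cover $X'$ is at most
\[
\delta^{|X'|}\big(e^{r'(X')}-1\big)\exp\big(N'(X')+(1-b')Q'(X'\cap\Irr(\psi))\big).
\]
This gives (IV). Property (I) holds by construction, and (V) is Lemma \ref{lem:tail}.

Since $k=O(\log\log L_k)$, our recursions give
\begin{gather*}
\log\omega_k,\ \log R_k=O(\log\log L_k),\qquad \log\lambda_k=O((\log\log L_k)^2),\\
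\log(1/b_k)=O((\log\log L_k)^3).
\end{gather*}
So these parameters, and also $\prod_{j\le k}C_d\omega_j$, are $L_k^{o(1)}$, uniformly in $k$. This
completes the induction.
\end{proof}

Note that (\ref{eq:J}), (\ref{eq:F}) and the bound on $J$ in Lemma \ref{lem:large} make no
assumption on the number of blocks.

\begin{proof}[Proof of Lemma \ref{lem:op}]
We work on $\Z^d$ and periodize at the end. The bounds on $\Gamma$ follow from (II) and the
Poincar\'e inequality in a block.

All derivatives of $\hat A$ of bounded order are $L^{o(1)}$, and its Hessian at $0$ is at most
$2\omega$. For real $|\eta|\le1/L$, Taylor's formula therefore gives
\[
\operatorname{Re}\hat A(\bk+i\eta)\ge\tfrac12\hat A(\bk)-C_d\omega|\eta|^2 .
\]
Conjugation by $e^{\eta\cdot x}$ changes $L^{-2}\Pi$ by at most $C_d|\eta|/L$ in norm. So for
$|\eta|\le c_d/(\omega L)$ the conjugate of $\Gamma^{-1}$ has real part at least
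$c_d/(\omega L^2)$. As in Combes and Thomas \cite{CT}, the operators
$\Gamma_t=(\Gamma^{-1}+t)^{-1}$, $t\ge0$, satisfy
\begin{equation}\label{eq:ct}
|\Gamma_t(x,y)|\le\big(t+c_d\omega^{-1}L^{-2}\big)^{-1}e^{-c_d|x-y|/(\omega L)} .
\end{equation}

Next let $G=(A+t+L^{-2})^{-1}$ and $\Sigma=L^{-2}(1-\Pi)$. The derivatives of order $a$ of the
symbol of $G$ are at most $L^{o(1)}(|\bk|+1/L)^{-2-a}$. Integrating by parts on dyadic shells,
\[
|G(0,x)|\le L^{o(1)}(1+|x|)^{2-d}(1+|x|/L)^{-d}.
\]
By Young's inequality, $G\Sigma$ has norm $L^{o(1)}$ on $\ell^\infty$, and norm $L^{-1/2+o(1)}$ from
$\ell^a$ to $\ell^{a'}$ when $1/a-1/a'=1/(2d)$. Now
\[
\Gamma_t=\sum_{i<d}(G\Sigma)^iG+(G\Sigma)^d\,\Gamma_t .
\]
The rows of the first sum have $\ell^1$ norm at most $L^{2+o(1)}$. The rows of the last term have
$\ell^2$ norm at most $L^{2-d/2+o(1)}$. Use Cauchy--Schwarz within distance $R_1L$, and
(\ref{eq:ct}) beyond it. This shows that the rows of $\Gamma_t$ have $\ell^1$ norm $\ls1$. For
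$t\ge L$ the Neumann series bounds them by $2/t$.

Since $\Gamma^{1/2}=\pi^{-1}\int_0^\infty t^{-1/2}\Gamma_t\,dt$ and
$\Omega^*\delta_B=\gamma L^{-2}1_B$, the kernel bounds hold for $\Gamma^{1/2}$ and $\Gamma\Omega^*$.
Truncate both using (\ref{eq:ct}), and adjust $H(x,B)$ for $x\in B$ to restore $H1=\gamma1$. Finally,
$\Gamma\Omega^*\psi$ is the minimizer in (\ref{eq:block}), and the minimum is at most
$C_d\omega|\nabla\psi|^2$. With the Poincar\'e inequality this gives (\ref{eq:Hen}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Fix $\alpha$. Let $\psi=\alpha/\gamma+z$ with $\|z\|\le4\Phi'^5$, and $v=Hz$. Then $u=\alpha+v$ and
\[
\theta=\alpha+\eta(v)+S\xi,\qquad \eta(v)=v+Sg(v).
\]
The map $\eta$ is entire, and $\|\eta(v)-\eta(0)\|\ls\|v\|$ for complex $\|v\|\le1$. Let $\varphi_i$
run over the functions $\tilde K(X,\theta)$ that appear in $F_B$, and the functions
\[
W_x(\theta)-W_x(\alpha)-w_x(\alpha)\cdot(\theta-\alpha)
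+\big(w_x(\alpha)-w_x(\alpha+v_x)\big)\cdot(\theta-\alpha-v),\qquad x\in B.
\]
Multiply each one by the indicator that $\|\theta-\alpha\|\le\Phi^3$ on the sites it depends on.
These indicators equal $1$ when no $\xi_x$ is large, and $\sum_i\sup|\varphi_i|\ls\Phi^3\bar r_B$.
We now remove the conditioning from $E_0$, and accordingly from $E_*$ and $Z_B$. This gives
\begin{gather*}
F_B(\psi)=\sum_{x\in B}W_x(\alpha)+w_B(\alpha)\cdot v+G(v)+O(e^{-\Phi}),\\
G(v)=\tfrac12\sum_{x\in B}g_x(v)^2+\log Z_B+\sum_iE_*\varphi_i .
\end{gather*}

Each $E_*\varphi_i$ involves at most one $t_D$. It is a ratio of two Gaussian integrals over
$\ls M^{1/50}$ coordinates of $\theta$, whose covariance is at least $(C_d\omega)^{-1}$. Moving the
mean from $\eta(0)$ to $\eta(v)$ inserts a factor $e^\chi$, where $\chi$ is affine in these
coordinates and holomorphic in $v$. On the complex polydisc $\|v\|\le M^{-1/90}$, the Gaussian second
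moment of $\chi$ is $\ls M^{1/50-1/45}$, and so it is at most $L^{-2}$. Since
$1\le t_D\le e^{\nu^2+1}$ and $\nu^2=L^{1/100}$, the tilted expectation of $|e^\chi-1|$ is at most
$1/2$. So $G$ is holomorphic on this polydisc, and there
\[
|G(v)-G(0)|\ls\Phi^3\bar r_B+1\{Z_B\text{ comes from a mild group}\}.
\]
For our $z$ we have $M^{1/90}\|v\|\le M^{-0.48}$. By Cauchy's estimate, each order in the Taylor series
$G(0)+G_1+G_2+\cdots$ gains a factor $M^{-0.48}$. This proves (\ref{eq:F}). It also gives
$\mathrm{aff}_B\le M^{-0.9}$, for any $\tilde q$ of the stated size.

For the $L^p$ bound, define $G^\circ$ and $F^\circ$ by omitting the tilt and all polymers that contain
a defect. They equal $G$ and $F_B$ except with probability $M^{2-p_1}$, and this event contributes
nothing of significance to $\|\mathrm{aff}_B\|_p$. We use the following claim.

\begin{claim}\label{cl:av}
Let $\varphi_i$ be functions of $\theta-\alpha$ and of the disorder in sets $A_i$ of at most $L$ sites,
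lying in $B^{+1}$. Suppose that $\sum_{i:\,y\in A_i}\|\sup|\varphi_i|\|_p\le\delta_0$ for all $y$. Let
$\Psi(v)=\sum_iE\varphi_i(\eta(v)+S\xi)$ with $\xi$ standard Gaussian. Then
$\|\Psi(v)-\E\Psi(v)\|_p\ls\Phi\sqrt M\,\delta_0$ for each $v$ in the polydisc.
\end{claim}

To prove it, resample the disorder in the cell of $y$. The functions with $y\in A_i$ contribute
$\ls\delta_0$ to the change of $\Psi$ in $L^p$. The change of $\eta(v)$ is bounded by a deterministic
function of $\ell^1$ norm $\ls\Phi$. By the argument above, $E\varphi_i(\eta+S\xi)$ is a Lipschitz
function of $\eta|_{A_i}$ with constant $\ls\sup|\varphi_i|$, whatever the real part of $\eta$ is. So
the total change is $\ls\Phi\delta_0$ in $L^p$. There are $\ls M$ relevant cells, and Burkholder's
inequality for the martingale that reveals them gives the claim.

We apply it with $\delta_0\ls\Phi^3M^{-4}$. The same resampling bound holds for
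$\sum_x(g_x(v)-g_x(0))(g_x(v)+g_x(0))$, by (\ref{eq:w}). Put $\tilde q(z)=\E G_2^\circ(Hz)$. By rotation
invariance it does not depend on $\alpha$, and it has the stated size. By Cauchy's formula,
\[
\|G^\circ_2(Hz)-\tilde q(z)\|_p\ls M^{-0.96}\,\Phi^4M^{1/2-4}.
\]
A quadratic form in $z$ has $L^{o(1)}$ coefficients, so this also holds for the supremum over $z$. The
terms of order three and more are $\ls M^{-1.44}\Phi^3M^{1-4}$ in $L^p$. Thus
$F^\circ(\alpha/\gamma+z)-\tilde q(z)$ is affine up to an error of $L^p$ norm $M^{-4.4}$.

In particular $\E F^\circ(\alpha/\gamma+z)-\tilde q(z)$ is affine up to $M^{-4.4}$. But $\E F^\circ$ is
invariant under adding constants. Hence $\tilde q(z)-\tilde q(z-z_B)$ is affine up to $2M^{-4.4}$ on
$\|z\|\le2\Phi'^5$. It remains to take the maximum over a net of spacing $1$ in $\alpha/\gamma$, which
costs a factor $P'^{1/p}\ls1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:large}]
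Fix a term of $J(Y)$, and let $\cL$, $V$ and the set $\cH$ of heavy blocks refer to this component.
Note that $\cH\subseteq\cL\cup I$. Let $\xi^l$ consist of the large coordinates of $\xi$ in $V$, and let
$\cE^{\rm irr}$ be the sum of $Q_x(\theta)$ over the irregular sites of $V$. The main point is that
\begin{equation}\label{eq:stab}
(a-a^0)(V)+(1-b)\cE^{\rm irr}\le(1-b_1)\hat Q(I)+\tfrac12(1-L^{-C})|\xi^l|^2+s(V).
\end{equation}

We first choose a neighborhood $U$ of $\cH$, which is empty if $\cH$ is. By (\ref{eq:poin}), and since
$\|\zeta\|\le P/2$,
\[
Q^0_B\le\Upsilon\cE(B^{+R_1}),\qquad |\zeta_B|^2\ls\cE(B^{+R_1}).
\]
Also $\bxi$ equals $S^*\Gamma^{-1}\zeta$, up to a local operator of norm $M^{-20}$ applied to $\bxi$. So
whenever $\cH\subseteq U\subseteq V$,
\begin{equation}\label{eq:xi}
|\xi_U|^2\ls\cE(U^{+2R_1})+M\Phi^2|U| .
\end{equation}
Let $U_i=V\cap\cH^{+10R_1i}$. By (\ref{eq:poin}) and (\ref{eq:xi}), $M\Phi^6|\cH|\ls\cE(U_1)$. By
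(\ref{eq:tame}), $\cE(U_i)\ls\cE(U_1)$ for $i=L^{o(1)}$. So $\cE(U_i)$ cannot grow geometrically for
long. Given $b_0=b/\Upsilon$, there is $2\le i\le b_0^{-1}(\log L)^2$ with
$\cE(U_{i+1}\setminus U_{i-1})\le b_0\cE(U_i)$. Take $U=U_i$. Then
\begin{equation}\label{eq:neg}
M\Phi^4|U|\ls\Phi^{-2}\cE(U).
\end{equation}
We call a quantity {\it negligible} if it is $\ls\Phi^{-1}\cE(U)$.

Let $\partial$ be the set of blocks within $4R_1$ of both $U$ and its complement. These blocks are tame.
Each of them lies in $U_{i+1}\setminus U_{i-1}$, or is more than $5R_1$ away from $\cL\cup I$ and then has
$\cE_B\ls M\Phi^4$. Hence $\cE(\partial)\le2b_0\cE(U)$. It follows that
\begin{equation}\label{eq:U}
|\xi_U|^2\ls\cE(U),\qquad Q^0(U)\le\Upsilon\cE(U).
\end{equation}

The last term of (\ref{eq:id}) involves only blocks within $R_1$ of both $U$ and its complement. There
$\bxi=2\sI^*(y+\sI\bxi)+O(M^{-10})$ and $|y_B|^2\le Q_B^0$. Since $\sI$ has norm at most $1$, this term
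is at most $\Upsilon\cE(\partial)$, up to a negligible error. The same is true of the sum of $\xi_x^2$
over these blocks. For $b_0$ small enough, (\ref{eq:id}) gives
\begin{equation}\label{eq:in}
\Delta(U)+(1-b)\cE(U)\le Q^0(U)+\tfrac12|\xi^l_U|^2-\tfrac78b\,\cE(U).
\end{equation}
We used that $|\bxi_U|^2-|\xi_U^l|^2$ is negligible, by (\ref{eq:neg}), (\ref{eq:U}) and
$\Phi|\xi_x^l|\le\Phi^{-1}|\xi^l_x|^2$.

Now let $x$ be an irregular site in $V\setminus U$. Near $x$, the field $\theta-S\xi^l$ has oscillation
$\ls\Phi^3$, which is much less than $T$. So $S\xi^l$ has a gradient of at least $T/2$ near $x$, and
\[
Q_x(\theta)\le(1+b/2)\,q_x(S\xi^l)+L^C\Phi^6 .
\]
The number of such sites is $\ls T^{-2}|\xi^l_{V_1}|^2$, where $V_1=(V\setminus U)^{+R_1}$. The sum of
$q_x(S\xi^l)$ over them is at most $(\frac12+M^{-10})|\xi^l_{V_1}|^2$. So they contribute at most
\begin{equation}\label{eq:out}
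\tfrac12(1-b/3)|\xi^l_{V\setminus U}|^2+\tfrac18b\,\cE(U)
\end{equation}
to $(1-b)\cE^{\rm irr}$. The irregular sites of $U$ contribute at most $(1-b)\cE(U)$.

Next consider $W_x(\theta)-W_x(u)-w_x(u_x)\cdot\zeta$. In a tame block it is
$\ls r_x+\Phi\|S\xi^l\|$, the norm being taken on $x^{+R}$. Indeed, use (\ref{eq:w}) if this norm is at
most $T$, and (III) if it is not. In any block, (III) gives the same bound with an additional
$\Phi^3+\gamma\Phi\|\psi^B\|$. The blocks that are not tame lie in $U$, and the sum of these additions
over them is negligible, by (\ref{eq:poin}) and (\ref{eq:neg}). The sum over $x$ of $\Phi\|S\xi^l\|$ is
$\ls\Phi^{-1}|\xi^l|^2$.

Finally, $Q^0(U)\le\hat Q(U^{+2R_1})$, and the regular blocks contribute negligibly to the right side. By
(\ref{eq:U}), $Q^0(U)-\frac14b\cE(U)\le(1-b_1)\hat Q(I)$ up to a negligible error. Add this to
(\ref{eq:in}) and (\ref{eq:out}), and use $|\xi^l_U|^2\ls\cE(U)$ on the remaining multiple of
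$-\cE(U)$. This proves (\ref{eq:stab}).

We now sum the terms. There are at most $8^{|Y|}$ ways to assign roles to the centers. Suppose first that
no spoiled block is within $R'$ of $Y$. Then $2s(V)\le|\cL\cup I|$, and the centers contribute as follows.
\begin{itemize}
\item A block at which the second summand was chosen gives at most $3s_B$.
\item The short polymers with center $B$ satisfy $\sum r(X)L^{-|X|/2}\le\bar r_B$. A long polymer meets at
most $C_d(1+|X|R/L)$ blocks, so it can pay $M^{-10}$ for each. Summing over families of polymers gives at
most $s_B$ for each center. Their non-mild defects give at most $e^{N'(Y)/16}$.
\item By (\ref{eq:stab}), integrating the large coordinates gives at most $e^{-\Phi^2}$ for each block of
$\cL$.
\end{itemize}
The mild groups within $3R_1$ of $\cL\cup I$ cost at most $e^L$ for each block of $\cL\cup I$. This covers
their tilts and the explicit polymers contained in their sets $D$. It is absorbed by $e^{-\Phi^2}$, or by
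halving $b_1$ and using (\ref{eq:coer}). The other tilts integrate to $1$. This gives the bound on $J$.
Near a spoiled block we only know that $s_B\le M^2$, and the term $M^{400}$ in $N'$ pays for this.

It remains to bound $d_B$. The bound $M^{300}$ follows from (III) and $P\le M^{101}$. The bound for regular
$B$ follows from the definition of $F_B$. For irregular $B$ compare $\psi$ with the constant $\psi_B$, and
write $t=\|\nabla\psi\|_B>T$. The terms $\hat W_B$, $\log Z_B$ and $\tilde q$ change by
$\ls\Phi't+M^{-2}t^2$. If $t^2\le M\Phi^6$, then $a_B^0$ changes by $\ls\Phi't$, by (\ref{eq:w}) and because
$B$ is not spoiled. Otherwise it changes by $\ls M\Phi^2+\sqrt M\Phi t$, by (III). All these quantities are
$\ls\Phi^{-2}t^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
The sum $\bar r_B$ has mean $\ls M^{-3}$, and its terms are at most $M^{-3/4}$. By the exponential Markov
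inequality, $\P(\bar r_B>M^{-1/2})\le\exp(-M^{1/5})$. Each coordinate of $H^*w_B(\alpha)$ is a sum of $M$
centered terms of size $\ls\gamma\Phi$, and $\gamma\sqrt M=L$. Hoeffding's inequality, with a union bound over
a net of spacing $1/M$ in $\alpha$, completes the first assertion.

By Rosenthal's inequality and $r_x^{2p}\le M^{-3p/4}r_x^p$,
\[
\|\bar r_B^{\,2}\|_p\ls M^{-6}+M^{1/p-3/4-4}.
\]
With Lemma \ref{lem:small} this gives $\|r'_B\|_p\le2M^{-4.3}\le M'^{-4}$.

Let $\bar N$ be the sum of $N_x$ over $B^{+20R_1}$. It has fewer than $M^2$ terms. For an independent family
with $s$ nonzero terms, $(\sum N_x)^{p_2}\le s^{p_2}\sum N_x^{p_2}$. Given any one term, $s$ has bounded
moments. Hence $\E(\bar N/\nu)^{p_2}\le1$. A non-mild defect in $B^{+1}$ forces either $\bar N>\nu^2$, or two
defects in $B^{+20R_1}$ at distance more than $\sqrt L$. Therefore
\begin{gather*}
\P(N'_B>0)\le\nu^{-p_2}+M^{4-2p_1}+e^{-L/2},\\
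\E(N_B'/\nu')^{p_2}\le\big(2(\log L)^2\nu/\nu'\big)^{p_2}+e^{-L/2}.
\end{gather*}
Both are at most $M'^{-p_1}$, because $\nu'/\nu\ge L^{1/20000}$.
\end{proof}

\section{Forces and block magnetizations}\label{sec:obs}

From now on $a=2\pi\alpha/P$ is the angle in radians, which has the same meaning at all levels. Let
$w^k(a)=\sum_xw_x(\alpha)$ be the total force at level $k$. When $n=\ell_K$ we write $n_j=n/\ell_j$. The torus
of level $K-1$ is then a single block. For a trigonometric polynomial $f$ put
\[
\cF_n(f,a)=n^{-1}\gamma_{K-1}\sum_xf(x/L_{K-1})\,w^{K-1}(a)_x .
\]

\begin{lemma}\label{lem:force}
For every deterministic vector $v$ we have $\|v\cdot w^k(a)\|_p\le L_k^{o(1)}\ell_k|v|$. As $K\to\infty$, the
processes $\cF_n(f,\cdot)$ converge jointly in law, in the uniform norm, to continuous centered Gaussian
processes $\cF(f,\cdot)$. Their covariance has the form
\[
\E\,\cF(f,a)\cF(f',a')=\mathcal C(a-a')\int ff' .
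\]
\end{lemma}

\begin{proof}
Write $\chi^0=w^0$ and $w^{j+1}=H_j^*w^j+\chi^{j+1}$. Then $\chi^{j+1}=\sum_B(w'_B-H^*w_B)$ is a sum of centered
local vectors. By (\ref{eq:w}), (\ref{eq:F}) and Lemma \ref{lem:tail}, these vectors and their derivatives in
$\alpha/\gamma$ have $L^p$ norm $O(1)$. The same holds at level $0$. So
$\|v\cdot\chi^j(a)\|_p\le L_j^{o(1)}|v|$, and the Sobolev inequality on unit intervals gives
\begin{equation}\label{eq:chi}
\big\|\sup_a|v\cdot\chi^j(a)|\big\|_p\le L_j^{0.1}|v| .
\end{equation}
Now $v\cdot w^k=\sum_{j\le k}v^j\cdot\chi^j$, where $v^j=H_j\cdots H_{k-1}v$. By (\ref{eq:Hen}), $H_j$ has norm at
most $C_d\omega_jL_j$. This proves the first assertion.

Take $k=K-1$ and $v=\gamma_kf(\cdot/L_k)$. By (\ref{eq:Hen}), $|\nabla v^j|\le L_k^{o(1)}$ for all $j$. The map
$\psi\mapsto\gamma\psi$ from blocks to sites multiplies norms by $L$. Applying (\ref{eq:Hen}) at each level, we get
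\[
\big|v^j-n_j^{1-d/2}f(\cdot/n_j)\big|\le n_jL_k^{-1+o(1)} .
\]
Therefore, uniformly in $a$ and in probability,
\[
\cF_n(f,a)=\sum_{j<K}\ell_j^{-1}\,n_j^{-d/2}\sum_xf(x/n_j)\,\chi^j(a)_x+o(1).
\]
By (\ref{eq:chi}), the terms with $j>j_0$ are uniformly small when $j_0$ is large. The terms with $j\le j_0$ form a
normalized sum of a periodic field of finite dependence range, which does not depend on $K$ and is smooth in $a$.
The central limit theorem for such fields applies, and tightness follows from the bound on the derivative. The
covariance depends only on $a-a'$ by rotation invariance.
\end{proof}

We turn to the spins. Fix a real function $f$ on the original sites with $|f|\le1$. For a site $x$ of level $k$ put
\[
\cO_x=\frac{P}{2\pi}\,\ell^{-d}\sum_{z\text{ in the cell of }x}f_z\sigma_z\in\mathbb C,
\qquad\text{so that}\qquad \cO'_B=L^{-d/2-1}\sum_{x\in B}\cO_x .
\]
Let $\mu(\cdot\mid\theta)$ denote conditional expectation given $\theta^k=\theta$. Call a torus {\it moderate} if its
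side at level $k$ lies in $[R^3,L^2]$.

\begin{lemma}\label{lem:loc}
Take two moderate tori whose disorders are coupled to agree on $x^{+R^2}$. Consider the largest difference between
the two values of $\mu(\cO_x\mid\theta)$, over pairs of configurations that are regular everywhere and agree on
$x^{+R^2}$. Its $L^p$ norm is at most $M^{-10}$.
\end{lemma}

\begin{proof}
We may assume that $\beta\ep\ge M^{-600}$. Indeed, the tori have at most $M^{102}$ original sites, so raising
$\beta\ep$ to this value changes the conditional expectations by less than $M^{-300}$ in $L^p$.

For $e\in\{1,i\}$, add $sf_ze$ to $\beta\ep h_z$ in the cell of $x$. The derivative of $\log\rho(\theta)$ at $s=0$ is
$2\pi P^{-1}\ell^d\,e\cdot\mu(\cO_x\mid\theta)$, and the second derivative is at most $\ell^{2d}\le M^{200}$. So it
suffices to compare the increments of $\log\rho(\theta)$ from $0$ to $s=M^{-1000}$.

The shift of $h$ has norm at most $1$, so the density of the shifted disorder is bounded in $L^2$. By (V) and
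Cauchy--Schwarz, neither torus has a defect before or after the shift, except with probability $O(M^{1-p_1/2})$.
Since $|\cO_x|\le P$, we may discard that event. Now use (\ref{eq:rep}) and (KP). Only the terms $W_y$ and the
clusters that come within $3R$ of $x$ contribute to the increment. They are the same on both tori, except for
clusters of size at least $R-7$. As $R\ge\log L$, those contribute less than any power of $1/M$.
\end{proof}

Let $\theta$ be a configuration on $x^{+R^2}$ of oscillation at most $T$. Extend it by the constant $\theta_x$ to the
torus of side $R^3$. Define $O_x(\theta)$ as the average of $\mu(\cO_x\mid\theta)$ over the disorder outside
$x^{+R^2}$. This function is local, linear in $f$ and covariant. By Lemma \ref{lem:loc} it approximates
$\mu(\cO_x\mid\theta)$ on every moderate torus. By symmetry,
\[
\E O_x(\alpha)=\frac P{2\pi}\,m_xe^{ia}\qquad\text{with $m_x$ real.}
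\]

\begin{lemma}\label{lem:lin}
There are deterministic real vectors $\tau_x$ on $x^{+R^2}$, linear in $f$ and covariant under translations, such that
\[
o_x:=\sup_{\alpha,\ \|z\|\le T/4}\big|O_x(\alpha+z)-O_x(\alpha)-ie^{ia}\tau_x\cdot z\big|
\]
satisfies $\|o_x\|_p\le M^{-2}$. For every set $X$ of sites,
\begin{equation}\label{eq:tau}
\Big|\sum_{x\in X}\tau_x\Big|\le L^{o(1)}|X|^{1/2}.
\end{equation}
Moreover, with errors of size at most $1/M$, in $\ell^1$ and in $L^p$ respectively,
\begin{align}
\tau'_B&\approx L^{-d/2-1}\sum_{x\in B}H^*\tau_x,\label{eq:r1}\\
O'_B(\alpha/\gamma)&\approx L^{-d/2-1}\sum_{x\in B}\big(O_x(\alpha)+ie^{ia}\,\tau_x\cdot SS^*w^k(a)\big).\label{eq:r2}
\end{align}
\end{lemma}

\begin{proof}
At level $0$ take $\tau_x=f_x\delta_x$. The bound (\ref{eq:tau}) follows by iterating (\ref{eq:r1}) over the cells of
$X$, since $H_j$ has norm at most $C_d\omega_jL_j$.

For the induction step use the torus with $R'^3$ blocks on a side, which is moderate at both levels. Let
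$\psi=\alpha/\gamma+z$ with $\|z\|\le T'/2$. As before, we may assume that there are no defects and no spoiled blocks.
By (\ref{eq:J}) and Lemma \ref{lem:large}, the law of $\xi$ given $\psi$ is within $O(\bar\jmath)$ of that of $E_0$ in
total variation, where $\bar\jmath=\sum_{B'}j_{B'}$. It has a large coordinate with probability $O(e^{-\Phi})$.
Without large coordinates, $\|\theta-\alpha\|\ls\Phi^2$. Conditioning on $\theta$ and using Lemma \ref{lem:loc} at both
levels gives
\[
O'_B(\psi)=L^{-d/2-1}\sum_{x\in B}E_0\,O_x(\theta)+\mathrm{err}.
\]
Up to $M^{-9}$ in $L^p$, we have $|\mathrm{err}|\ls\bar\jmath\,M^{-1/2}(M\Phi^2+o(B))$, uniformly in $\psi$. Now
$\|\bar\jmath\|_p\ls M^{-3}$ and $\bar\jmath\ls M^{-0.49}$. Also $\E\,o(B)\le M^{-1}$ and
$\|o(B)-\E\,o(B)\|_p\ls M^{-3/2}$. Hence $\|\sup|\mathrm{err}|\|_p\le M^{-2.4}$.

In the notation of the proof of Lemma \ref{lem:small},
\[
\sum_{x\in B}E_0O_x(\theta)=\sum_{x\in B}\big(O_x(\alpha)+ie^{ia}\tau_x\cdot\eta(v)\big)+\Psi(v)+O(e^{-\Phi}).
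\]
Here $\Psi$ is as in Claim \ref{cl:av}, built from the remainders bounded by $o_x$, so that $\delta_0\ls M^{-2}$. By
(\ref{eq:w}), replacing $\eta(v)$ by $v+SS^*w^k(a)$ changes the sum by $\ls\bar r_B$. By Cauchy's estimate and the claim,
\[
\Psi(v)=\Psi(0)+\E\Psi_1(v)+\text{an error of $L^p$ norm }\ls M^{-0.48}\Phi M^{1/2-2}+M^{-0.96}M^{1-2},
\]
where $\Psi_1$ is the linear term. By symmetry, $\E\Psi_1(Hz)$ is $ie^{ia}$ times a real linear form in $z$ that does not
depend on $\alpha$. We define $\tau_B'$ by adding this form, multiplied by $L^{-d/2-1}$, to the right side of
(\ref{eq:r1}). Since $\|o(B)\|_p\le1/M$, this gives (\ref{eq:r1}) and (\ref{eq:r2}). After multiplication by
$L^{-d/2-1}$, all the errors are $O(M^{-2.4})$ in $L^p$. A net of spacing $1$ in $\alpha/\gamma$ gives
$\|o_B'\|_p\ls M^{-2.4}$, which is less than $M'^{-2}$.
\end{proof}

For $f\equiv1$, neither $m_x$ nor the sum of the entries of $\tau_x$ depends on $x$. Both equal $1$ at level $0$. By
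(\ref{eq:r1}), (\ref{eq:r2}) and $H1=\gamma1$, they change by at most $1/M$ in each step. So they converge to limits $m>0$
and $\tilde m>0$ respectively.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $n=\ell_K$. Symbols without an index now refer to level $K-1$, whose torus is a single block of side $L$. The term
$o(1)$ means convergence to $0$ in probability as $K\to\infty$. With probability tending to $1$, there is no defect and the
block is not spoiled. We assume this.

Fix a real trigonometric polynomial $f$ of mean zero, and apply Section \ref{sec:obs} to $f(\cdot/n)$. Then
\[
\sigma_n(f)=\beta^{-1/2}n^{-1}L^{-d/2-1}\sum_x\cO_x .
\]
By linearity and translation covariance, $\sum_xm_x=0$ for large $K$, and $\sum_x\tau_x=f_n(\cdot/L)$ for a trigonometric
polynomial $f_n$ with the same frequencies as $f$. Within distance $R^2$ of a site, $f$ is constant up to $O(R^2/L)$. So
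$f_n\to\tilde mf$, by (\ref{eq:tau}). Put
\[
G_f(\alpha+z)=ie^{ia}\,\beta^{-1/2}n^{-1}L^{-d/2-1}\sum_xf_n(x/L)\,z_x .
\]

\begin{claim}\label{cl:G}
$\mu(\sigma_n(f)\mid\theta)=G_f(\theta)+o(1)$, uniformly over $\theta=\alpha+z$ with $\|z\|\le T/4$.
\end{claim}

We postpone the proof. For a unit vector $e$ let $h^t=h+tn^{-d/2}f(\cdot/n)e$. For fixed $t$, the density of $h^t$ with
respect to $h$ is bounded in $L^2$ uniformly in $n$. So every $o(1)$ statement about $h$ also holds for $h^t$. The function
$t\mapsto\log\rho(\theta;h^t)$ is convex, and its derivative is $\beta\ep n^2\,e\cdot\mu(\sigma_n(f)\mid\theta)$, computed
with $h^t$. Applying the claim at $t=0$ and $t=1$, we get, uniformly in $\theta$,
\begin{equation}\label{eq:lap}
\log\mu\big(e^{\beta\ep n^2e\cdot\sigma_n(f)}\mid\theta\big)=\log\frac{\rho(\theta;h^1)}{\rho(\theta;h)}
=\beta\ep n^2\big(e\cdot G_f(\theta)+o(1)\big).
\end{equation}
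Markov's inequality with $e=\pm1,\pm i$ shows that, given such a $\theta$,
\begin{equation}\label{eq:conc}
\sigma_n(f)=G_f(\theta)+o(1).
\end{equation}

Let $a_n$ be the angle of the single block spin $\theta^K$, and $\alpha_n=\gamma\theta^K$. By (\ref{eq:J}) and Lemma
\ref{lem:large}, the law of $\theta$ given $\theta^K$ is within $o(1)$, in total variation, of the law of
\[
\alpha_n+SS^*w^{K-1}(a_n)+S\xi
\]
under $E_0$. In particular $\|\theta-\alpha_n\|\le T/4$. The term $S\xi$ contributes $O(\sqrt\omega/n)=o(1)$ to $G_f$.

On functions of mean zero, $\Gamma=A^{-1}$. Write $\hat A_k(\bk)=\bk\cdot\kappa_k\bk+O(L_k^{o(1)}|\bk|^3)$. The inverse of the
form in (\ref{eq:block}) is $1+\Omega A^{-1}\Omega^*$, whose symbol is asymptotic to $1/(\bk\cdot\kappa_k\bk)$ as $\bk\to0$. So
$\kappa_{k+1}=\kappa_k+O(1/M_k)$, and $\kappa_k$ converges to a positive definite matrix $\kappa$. Now (\ref{eq:conc}) becomes
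\begin{equation}\label{eq:final}
\sigma_n(f)=ie^{ia_n}\,\tilde m\,\beta^{-1/2}\,\cF_n\big((-\nabla\cdot\kappa\nabla)^{-1}f,\ a_n\big)+o(1).
\end{equation}
For $f\equiv1$, the proofs of Claim \ref{cl:G} and of (\ref{eq:conc}) apply with the additional term $n^{d/2-2}m_xe^{ia}$ in
$G_f$. They give
\[
n^{-d}\sum_z\sigma_z=me^{ia_n}+o(1).
\]

We next show that the limiting force is not degenerate. Let $z=n\gamma f(\cdot/L)$. Since $n\ls1$, we have $\|z\|\le1$. By
(\ref{eq:rep}) and (\ref{eq:w}),
\[
\log\rho(\alpha+z)-\log\rho(\alpha)=n^2\cF_n(f,a)-\tfrac12z\cdot Az+O(1).
\]
Subtract (\ref{eq:lap}) at $\theta=\alpha$ from (\ref{eq:lap}) at $\theta=\alpha+z$. Uniformly in $a$,
\[
\cF_n(f,a;h^1)-\cF_n(f,a;h)=\sqrt\beta\,\ep\,\tilde m\,(e\cdot ie^{ia})\int f^2+o(1).
\]
Suppose that $f\neq0$ and that $\int\cF(f,a)\,\varpi(da)=0$ a.s.\ for some finite measure $\varpi$. Then
$\int\cF_n(f,a)\,\varpi(da)=o(1)$ for $h$, and hence also for $h^1$. As $e$ is arbitrary, $\int e^{ia}\varpi(da)=0$. This is
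false for a point mass, so $\mathcal C(0)>0$. It is also false for Lebesgue measure on a proper arc. By the form of the
covariance in Lemma \ref{lem:force}, it follows that
\[
\mathcal V(a)=\int_0^a\cF(1,a')\,da'
\]
has increments of positive variance between distinct points of the circle. A continuous Gaussian process on a compact metric
space, whose increments all have positive variance, has a.s.\ a unique maximum \cite[Lemma 2.6]{KiP}. Let $\Theta$ be the point
where $\mathcal V$ attains it.

By (\ref{eq:J}), $\log\rho_K$ equals $F_B$ up to a constant and an error $O(1)$. Here $H^*w_B=n\cF_n(1,a)$. Applying
(\ref{eq:F}) in unit steps, we find that the logarithm of the density of $a_n$ given $h$ is
\[
\text{const}+\frac{nP_K}{2\pi}\Big(\int_0^a\cF_n(1,a')\,da'+o(1)\Big),
\]
uniformly in $a$. (In particular $\mathcal V$ is periodic.) By Lemma \ref{lem:force} and Laplace's method, $a_n\to\Theta$ jointly
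with the processes $\cF_n$. The angle $\Theta$ is uniform, by rotation invariance. It is a function of $\cF(1,\cdot)$, which is
independent of the processes $\cF(f,\cdot)$ with $\int f=0$. These processes are stationary. So $f\mapsto\cF(f,\Theta)$, on
functions of mean zero, is $\mathcal C(0)^{1/2}$ times a white noise independent of $\Theta$.

Finally, the limit in (\ref{eq:final}) is invariant under the symmetries of the cube, so $\kappa$ is a scalar. The theorem follows
with $c=\tilde m\,\kappa^{-1}(\mathcal C(0)/\beta)^{1/2}$. \qed

\begin{proof}[Proof of Claim \ref{cl:G}]
By Lemmas \ref{lem:loc} and \ref{lem:lin}, and since $\sum_xm_x=0$, it suffices to show that $\sup_a|Y(a)|=o(n)$, where
\[
Y(a)=L^{-d/2-1}\sum_x\big(O_x(\alpha)-\E O_x(\alpha)\big).
\]
Iterate (\ref{eq:r2}) down to level $0$, where $O_x$ is deterministic. Writing $\tau^j$ for the sum of all the $\tau_x$ at level $j$,
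\[
Y(a)=ie^{ia}\sum_{j\le K-2}n_j^{-d/2-1}\,\tau^j\cdot S_jS_j^*w^j(a)+\text{errors}.
\]
At each level the centered errors are local, so in total they are $O(1)$ in $L^p$. By (\ref{eq:tau}) and Lemmas \ref{lem:op} and
\ref{lem:force}, the $j$-th term has $L^p$ norm at most
\[
L^{o(1)}\,n_j^{-1}L_j^2\ell_j=L^{o(1)}\,\ell_{j+1}^2/n .
\]
Since $\ell_{K-1}=n/L$, we get $\|Y(a)\|_p\le nL^{-2+o(1)}+O(1)$. The maximum over a net of spacing $1$ in $\alpha$ costs a factor
$O(L^{0.06})$. Between the points of the net, $Y$ varies by at most $L^{-d/2-1}\sum_x(o_x+\E o_x)=o(1)$. The claim follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} A. Aharony, Y. Imry and S.-K. Ma, Lowering of dimensionality in phase transitions with random fields,
{\it Phys. Rev. Lett.} {\bf 37} (1976).

\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions,
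{\it Comm. Math. Phys.} {\bf 130} (1990).

\bibitem{Ba} T. Ba\l aban, A low temperature expansion for classical $N$-vector models. I,
{\it Comm. Math. Phys.} {\bf 167} (1995).

\bibitem{BK} J. Bricmont and A. Kupiainen, Phase transition in the 3d random field Ising model,
{\it Comm. Math. Phys.} {\bf 116} (1988).

\bibitem{BY} D. Brydges and H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields,
{\it Comm. Math. Phys.} {\bf 129} (1990).

\bibitem{CT} J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators,
{\it Comm. Math. Phys.} {\bf 34} (1973).

\bibitem{CDM} C. Cotar, J.-D. Deuschel and S. M\"uller, Strict convexity of the free energy for a class of non-convex gradient
models, {\it Comm. Math. Phys.} {\bf 286} (2009).

\bibitem{Cr} N. Crawford, Random field induced order in low dimension I, arXiv:1208.3149.

\bibitem{DHP} P. Dario, M. Harel and R. Peled, Quantitative disorder effects in low-dimensional spin systems, arXiv:2101.01711.

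\bibitem{DHP2} P. Dario, M. Harel and R. Peled, Random-field random surfaces,
{\it Probab. Theory Related Fields} {\bf 186} (2023).

\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled, Minimal surfaces in random environment, arXiv:2401.06768.

\bibitem{DZ} J. Ding and Z. Zhuang, Long range order for random field Ising and Potts models, arXiv:2110.04531.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking,
{\it Comm. Math. Phys.} {\bf 50} (1976).

\bibitem{GS} C. Garban and T. Spencer, Continuous symmetry breaking along the Nishimori line,
{\it J. Math. Phys.} {\bf 63} (2022).

\bibitem{GK} K. Gaw\c edzki and A. Kupiainen, A rigorous block spin approach to massless lattice theories,
{\it Comm. Math. Phys.} {\bf 77} (1980).

\bibitem{Im} J. Z. Imbrie, The ground state of the three-dimensional random-field Ising model,
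{\it Comm. Math. Phys.} {\bf 98} (1985).

\bibitem{IM} Y. Imry and S.-K. Ma, Random-field instability of the ordered state of continuous symmetry,
{\it Phys. Rev. Lett.} {\bf 35} (1975).

\bibitem{KiP} J. Kim and D. Pollard, Cube root asymptotics, {\it Ann. Statist.} {\bf 18} (1990).

\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models,
{\it Comm. Math. Phys.} {\bf 103} (1986).

\bibitem{La} A. I. Larkin, Effect of inhomogeneities on the structure of the mixed state of superconductors,
{\it Sov. Phys. JETP} {\bf 31} (1970).

\bibitem{SS} M. Schwartz and A. Soffer, Exact inequality for random systems: application to random fields,
{\it Phys. Rev. Lett.} {\bf 55} (1985).

\bibitem{Yo} A. P. Young, On the lowering of dimensionality in phase transitions with random fields,
{\it J. Phys. C} {\bf 10} (1977).

\end{thebibliography}

\end{document}
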